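\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\wh}{\widehat}
\newcommand{\wt}{\widetilde}
\newcommand{\e}{\epsilon}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\poly}{poly}

\title{A Deterministic Dimension-Independent\\ Sparse Fourier Transform in Time $\widetilde O(k^{1.47})$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the recovery of a signal $x:[n]^d\to\C$ whose Fourier transform has at most $k$ non-zero entries, where $n$ is a power of two and $N=n^d$. Bringmann, Kapralov, Makarov, Nakos, Yagudin and Zandieh solved this problem in every dimension in time almost quadratic in $k$. They also gave evidence that quadratic time is the limit for algorithms that successively subtract the frequencies they have found.

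We give a deterministic algorithm with running time $k^{1.47}\poly(\log N)$ in every dimension. Its sample set is explicit and non-adaptive. A second version reads only $k^{1+\e}\poly(\log N)$ samples, for any fixed $\e>0$, and runs in time $k^{1.54}\poly(\log N)$.

The main ingredient is a family of measurements, formed from powers of short sums of characters, from which a known sparse signal can be subtracted in fewer than $k^{3/2}$ operations. We combine it with a deterministic recovery scheme that needs an almost linear number of these measurements.
\end{abstract}

\section{Introduction.}

The Sparse Fourier Transform problem asks for the Fourier transform of a signal with few non-zero frequencies, in time that depends mainly on the number $k$ of these frequencies and only logarithmically on the signal length $N$. In one dimension the subject goes back to Prony's method, which was brought to computer algebra by Ben-Or and Tiwari~\cite{BT88}. On the Boolean cube it starts with Goldreich and Levin~\cite{GL89} and Kushilevitz and Mansour~\cite{KM93}.

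For the groups $\Z_n^d$ on which the Cooley--Tukey FFT operates, the two extreme cases are well understood. Running time $k\poly(\log N)$ is known for $d=1$~\cite{HIKP12} and for constant $d$~\cite{Kap16}, but these methods lose a factor exponential in $d$. For $n=2$, Cheraghchi and Indyk~\cite{CI17} gave a deterministic algorithm with running time $k^{1+\e}\poly(\log N)$.

Less is known when $n$ and $d$ are both arbitrary. Kapralov, Velingker and Zandieh~\cite{KVZ19} recovered exactly $k$-sparse signals in time $k^3\poly(\log N)$. Bringmann, Kapralov, Makarov, Nakos, Yagudin and Zandieh~\cite[Theorem~1]{BKM21} improved this to
\begin{equation}\label{eq:old}
k^2\cdot 2^{8\sqrt{\log k\cdot\log\log N}}\cdot\poly(\log N).
\end{equation}
Their algorithm is adaptive. It is deterministic once it is given sample sets with the restricted isometry property, which are obtained by random sampling. Recently, Cheraghchi and Lyu~\cite{CL26} gave a randomized non-adaptive algorithm that tolerates arbitrary noise. Given an estimate of the noise level, it uses $O(k\log k\log N)$ samples and $k^{7/2}\poly(\log N)$ time. To our knowledge, \eqref{eq:old} is the best published running time for the exact problem, even among randomized algorithms.

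\paragraph{Our results.} We improve~\eqref{eq:old} in the same model of computation.
\begin{itemize}
\item The exponent of $k$ drops from $2$ to $1.47$. The algorithm uses no randomness and no advice, and it fixes all sample positions in advance.
\item With exponent $1.54$, the number of samples can be made almost linear in $k$.
\end{itemize}
We do not reach almost linear time, and we do not treat noise. Section~\ref{sec:barrier} describes an obstacle to the former.

\section{Computational Task and Statement of Results.}

Throughout, $n\ge2$ is a power of two, $N=n^d$, $1\le k\le N$, and $[m]=\{0,\dots,m-1\}$. Logarithms are binary, and $\wt O(\cdot)$ hides a factor $\poly(\log N)$ whose degree does not depend on $n$ or $d$. The Fourier transform is $\wh x_f=\sum_t x_t e^{-2\pi i f^\top t/n}$.

\begin{center}
\begin{tabular}{|ll|}
\hline
\multicolumn{2}{|l|}{Exact Sparse Fourier Transform}\\
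Input: & $n,d,k$, and oracle access to $x:[n]^d\to\C$ with $\|\wh x\|_0\le k$.\\
Output: & The non-zero entries of $\wh x$ and their positions.\\
\hline
\end{tabular}
\end{center}

As in~\cite{BKM21}, arithmetic over $\C$ is exact and has unit cost. On complex numbers we use only the field operations, tests for zero, the root of unity $e^{2\pi i/n}$, and finitely many fixed constants. Nothing is assumed about the magnitudes of the coefficients.

\begin{theorem}[Exact Sparse FFT below exponent $3/2$]\label{thm:fast}
The Exact Sparse Fourier Transform can be computed deterministically, from non-adaptive samples, in time $\wt O(k^{1.467})$.
\end{theorem}

\begin{theorem}[Almost linear sample complexity]\label{thm:few}
For every fixed $\e>0$, the Exact Sparse Fourier Transform can be computed deterministically, from $\wt O(k^{1+\e})$ non-adaptive samples, in time $\wt O(k^{1.536})$.
\end{theorem}

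Both running times include the construction of the sample set, and both theorems are instances of one trade-off. Let $\omega(u,v,w)$ be the exponent of multiplying an $X^u\times X^v$ matrix by an $X^v\times X^w$ matrix. Fix positive integers $\kappa,B,b$ with $2\le b\le 2^{\kappa/2}$, and put
\[
a=2^B,\qquad R=\kappa+B,\qquad \gamma=\log b,\qquad \gamma'=\log(a+b-1),
\]
\begin{equation}\label{eq:exponents}
\begin{aligned}
\rho&=\frac1R\left(\kappa+\log\binom{a-1+B}{B}\right),\\
\tau&=\frac1R\max\Big\{\gamma'+\omega\big(\tfrac\kappa2,R-\gamma,\tfrac\kappa2\big),\ \ R-\gamma+\omega\big(\tfrac\kappa2,\gamma,\gamma'\big)\Big\}.
\end{aligned}
\end{equation}

\begin{theorem}[Trade-off]\label{thm:general}
For every fixed $\e>0$, the Exact Sparse Fourier Transform can be computed deterministically, from $\wt O(k^{\rho+\e})$ non-adaptive samples, in time $\wt O(k^{\max\{\rho,\tau\}+\e})$.
\end{theorem}

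The numerical exponents use the recent bounds on matrix multiplication quoted in Theorem~\ref{thm:mm}. With schoolbook matrix multiplication, the algorithm of Theorem~\ref{thm:fast} still runs in time $\wt O(k^{1.8})$.

\section{Technical overview.}

\subsection{Previous Techniques.}

The algorithm of~\cite{BKM21} explores the FFT computation tree with a hierarchy of sparsity budgets. To test a subtree, it evaluates the part of the signal found so far at unstructured points. That paper proves that evaluating a $k$-sparse signal at $k$ arbitrary points takes $k^{2-o(1)}$ time under the Orthogonal Vectors Hypothesis. Our algorithm also subtracts what it has found. The lower bound does not apply to it, because we choose the measurements and give them a product structure.

\subsection{Our Techniques.}

\paragraph{Measurements.} If $\wh x$ is supported on $(n/2)\Z_n^d$, then $x_t$ depends only on $t\bmod 2$. Long arithmetic progressions are useless for such a signal, and the natural sample set is a cube $\{\sum_{i\le r}e_it_i: e\in\{0,1\}^r\}$ with $2^r\approx k$. Evaluating a known $k$-sparse signal on a cube means computing a sum
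\begin{equation}\label{eq:cube}
\sum_{j=1}^{k}c_j\,(1,z_{j,1})\otimes\dots\otimes(1,z_{j,r}).
\end{equation}
Splitting the factors into two halves turns this into a $\sqrt k\times k\times\sqrt k$ matrix product. The product currently costs $k^{25/16+o(1)}$, and it can never cost less than $k^{3/2}$, the size of the matrices.

To go lower, we change the measurements. We replace four of the factors $(1,z_i)$ by the single factor $(1,y,\dots,y^{15})$, where $y$ is a linear combination of the four variables. This still separates the sixteen sign patterns. It needs more samples, since the powers of $y$ involve many monomials. In return, four variables of degree one become one variable of degree fifteen, and variables of high degree can be handled cheaply by interpolation. The two effects balance when we convert four out of every seventeen variables.

Taking powers of a general operator in place of a shift is the idea behind generalized Prony methods~\cite{GKS91}. Our summation algorithm builds on the method of N\"usken and Ziegler~\cite{NZ04}, which extends that of Brent and Kung~\cite{BK78}. We avoid genericity assumptions by a power series deformation, as in Strassen's elimination of divisions~\cite{Str73}.

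\paragraph{Recovery.} We then recover the signal deterministically from an almost linear number of these measurements. A composition lemma builds a recovery scheme for a group from schemes for a subgroup and its quotient. It adapts the hierarchical error correction of~\cite{BKM21}; a related argument for product groups appears in the interpolation of character sums~\cite{DG91}. Following Cheraghchi and Indyk~\cite{CI17}, we hash with the expanders of Guruswami, Umans and Vadhan~\cite{GUV09}, and we decode by iterated voting in the manner of~\cite{BIR08}. These tools reduce the dimension to about $\log k$, and they handle groups of small exponent.

For large exponent, we put two frequencies in the same class if their difference has small order. We construct hash functions into $o(\log k)$ dimensions that isolate almost all frequencies in small classes. Once these frequencies are subtracted, few classes remain. We can therefore recurse on the quotient group with a much smaller sparsity.

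\subsection{The remaining barrier.}\label{sec:barrier}

One would like running time $k^{1+o(1)}\poly(\log N)$. We can neither achieve nor exclude it. The direct route would be to compute~\eqref{eq:cube}, for $k=2^r$ and arbitrary $z_{j,i}$, with $k^{1+o(1)}$ operations. This would have a strong consequence for Max-Cut.

Indeed, split the $v=2r$ vertices of a graph into two halves. The cut value is a quadratic polynomial in the assignments $s,t\in\{0,1\}^r$ to the halves. Hence, for $\vartheta\ne0$, the sum $\sum_{s,t}\vartheta^{\mathrm{cut}(s,t)}$ has the form $\sum_t g_t\sum_s c_s\prod_i z_{s,i}^{t_i}$. By interpolation in $\vartheta$, an algorithm with exponent $c\ge1$ for~\eqref{eq:cube} solves Max-Cut with $2^{cv/2}\poly(v)$ arithmetic operations. Williams's algorithm~\cite{Wil05} has exponent $\omega v/3$, which is $3v/4$ for $\omega=9/4$. So any $c<3/2$ would already beat that bound. This is not a lower bound for Sparse FFT. Theorem~\ref{thm:fast} gets below $3/2$ because it never computes~\eqref{eq:cube}.

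\paragraph{Roadmap.} Section~\ref{sec:prelim} lists the results we cite. Section~\ref{sec:meas} defines the measurements and gives the subtraction algorithm. Sections~\ref{sec:schemes}--\ref{sec:logdim} construct the recovery scheme, and Section~\ref{sec:final} proves the three theorems.

\section{Preliminaries and Notation.}\label{sec:prelim}

All groups below have the form $G=\Z_m^r$ with $2\le m\mid n$ and $r\le\poly(\log N)$. Their elements are frequencies, and their characters are $\chi_t(f)=e^{2\pi i f^\top t/m}$. For $c\in\C^G$ and a map $A:G\to G'$, let
\[
A_*c\,(f')=\sum_{f:\,Af=f'}c(f).
\]
For a function $g$ on $G$, we write $gc$ for the pointwise product. Neither operation increases sparsity.

We often apply a Kronecker product of $q$ matrices of constant size, all equal or all square, to a vector. Applying one factor at a time (Yates's algorithm) costs $O(q)$ times the larger of the input and output lengths.

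\begin{theorem}[{\cite[Theorem~1.1]{Uzn26}, extending~\cite{Ope26}; see also~\cite[Theorem~1.2]{ABZ26}}]\label{thm:mm}
For all $u,v,w>0$, over $\C$,
\[
\omega(u,v,w)\le\frac{(uv+vw+wu)^2}{4uvw}.
\]
\end{theorem}

\begin{theorem}[{\cite[Theorem~3.3]{GUV09}}]\label{thm:guv}
Let $F$ be an irreducible polynomial of degree $r$ over $\F_Q$, and let $h,t$ be positive integers. For a polynomial $p$ of degree less than $r$ and for $\sigma\in\F_Q$, put
\[
A_\sigma(p)=\big((p^{h^i}\bmod F)(\sigma)\big)_{i\in[t]}\in\F_Q^t .
\]
Every set $U$ of at most $h^t$ such polynomials satisfies $\sum_\sigma|A_\sigma(U)|\ge\big(Q-(r-1)(h-1)t\big)|U|$.
\end{theorem}

If $Q$ and $h$ are powers of two, the maps $A_\sigma$ are $\F_2$-linear, as used in~\cite{CI17}. Irreducible polynomials in characteristic two can be found in deterministic polynomial time~\cite{Sho90}.

From now on $\kappa,B,b$ are fixed. The trivial bounds on $\omega(\cdot,\cdot,\cdot)$ and the inequality $a+b-1<ab$ give $1\le\tau<2$. We also fix $0<\e\le 2-\tau$ and put $\theta=(1+\e)(\tau+\e)$. Implied constants depend only on $\kappa,B,b,\e$.

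\section{Measurements with Fast Subtraction.}\label{sec:meas}

For $z\in\C^R$ define
\[
\Phi(z)=(1,z_1)\otimes\dots\otimes(1,z_\kappa)\otimes(1,y,\dots,y^{a-1})\in\C^{2^R},
\qquad y=\sum_{l=1}^B2^l z_{\kappa+l}.
\]
For $z\in\C^{Rq}$, cut $z$ into $q$ consecutive \emph{units} $z^{(1)},\dots,z^{(q)}\in\C^R$, and let
$\Phi_q(z)=\Phi(z^{(1)})\otimes\dots\otimes\Phi(z^{(q)})$.

\begin{definition}[Queries and answers]
A \emph{query} on $G$ is a list $(\psi_1,\dots,\psi_{Rq})$ of characters of $G$, with $q\ge1$. Its \emph{size} is $2^{Rq}$. A \emph{twist} is an arbitrary function $w$ from the characters of $G$ to the unit circle. The \emph{answer} of $c\in\C^G$ to the query, under the twist $w$, is the vector
\[
\sum_{f\in G}c(f)\,\Phi_q\big(w(\psi_1)\psi_1(f),\dots,w(\psi_{Rq})\psi_{Rq}(f)\big).
\]
\end{definition}

Twists arise when we restrict a vector to a coset. For the input signal we need only $w\equiv1$.

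\begin{lemma}[Answers from samples]\label{lem:samples}
The answer of $\wh x$ to a query of size $M\le\poly(N)$ on $\Z_n^d$, under the twist $w\equiv1$, can be computed in time $\wt O(M^\rho)$ from at most $M^\rho$ samples of $x$. The sample positions depend only on the query.
\end{lemma}

\begin{proof}
Consider the monomials with degree at most one in each of $z_1,\dots,z_\kappa$ and total degree less than $a$ in the other $B$ variables. There are $2^{\rho R}$ of them, and $\Phi(z)$ is a fixed matrix $\Lambda$ times the vector of these monomials. So $\Phi_q(z)$ is $\Lambda^{\otimes q}$ times a vector of $M^\rho$ monomials. A monomial in characters is a character $\chi_t$, and $\sum_f\wh x_f\chi_t(f)=Nx_t$. We read these samples and apply $N\Lambda^{\otimes q}$.
\end{proof}

\begin{lemma}[Fast summation]\label{lem:sum}
Let $M=2^{Rq}$. Given $z_1,\dots,z_s\in\C^{Rq}$ and $c_1,\dots,c_s\in\C$, the vector $\sum_jc_j\Phi_q(z_j)$ can be computed deterministically with $O((s+M)^{\tau+\e})$ operations.
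\end{lemma}

\begin{proof}
Since $\lceil s/M\rceil M^{\tau+\e}\le(s+M)^{\tau+\e}$, it suffices to treat $s=M$. Split the $\kappa q$ two-dimensional factors into two halves. After reordering coordinates,
\[
c_j\Phi_q(z_j)=u_j\otimes v_j\otimes(y_j^e)_{e\in[a]^q},
\]
where $y_j\in\C^q$, we write $y^e=y_1^{e_1}\cdots y_q^{e_q}$, and $u_j,v_j$ have at most $m_0=2^{\lceil\kappa q/2\rceil}$ entries.

Divide the indices $j$ into $\lceil M/b^q\rceil$ \emph{batches} of size $b^q$, padding with zero terms. Within each batch, assign to the indices the distinct points $p_j\in[b]^q$. We work over the ring $\mathcal R=\C[\xi]/(\xi^{aq})$ with the points $Y_j=p_j+\xi(y_j-p_j)$, and we compute
\[
F(i,i',e)=\sum_ju_j(i)\,v_j(i')\,Y_j^e\qquad(e\in[a]^q).
\]
As polynomials in $\xi$, these sums have degree less than $aq$. So nothing is lost in $\mathcal R$, and substituting $\xi=1$ at the end gives the required vector. Let $\Gamma=[a+b-1]^q$.

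\emph{Step 1: interpolate the $v_j$.} For each batch and each $i'$, we find a polynomial $Q_{i'}$ over $\mathcal R$ in $q$ variables, with individual degrees less than $b$, such that $Q_{i'}(Y_j)=v_j(i')$ for all $j$ in the batch. This is a linear system $WQ=V$ with $W=(Y_j^e)_{j,\,e\in[b]^q}$ and $V=(v_j(i'))_{j,i'}$.

The value $W_0$ of $W$ at $\xi=0$ is a Kronecker power of an invertible Vandermonde matrix. Start with $Q=0$ and repeat
\[
Q\leftarrow Q+W_0^{-1}(V-WQ).
\]
Each round multiplies $V-WQ$ by $I-WW_0^{-1}$, which is divisible by $\xi$. So $aq$ rounds solve the system. We then evaluate every $Q_{i'}$ on the grid $\Gamma$.

\emph{Step 2: move the $u_j$ to the grid.} For each batch, one matrix product gives the moments $\sum_{j\in\text{batch}}u_j(i)Y_j^e$ for all $i$ and all $e\in\Gamma$. By inverting a Kronecker power of a Vandermonde matrix, we find weights $\nu_i(p)\in\mathcal R$ on the points $p\in\Gamma$ with the same moments. By linearity,
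\begin{equation}\label{eq:quadrature}
\sum_{j\in\text{batch}}u_j(i)\,H(Y_j)=\sum_{p\in\Gamma}\nu_i(p)\,H(p)
\end{equation}
for every polynomial $H$ over $\mathcal R$ with individual degrees at most $a+b-2$.

\emph{Step 3: combine the batches.} Apply~\eqref{eq:quadrature} to $H(Y)=Q_{i'}(Y)Y^e$ and sum over the batches:
\[
F(i,i',e)=\sum_{p\in\Gamma}p^e\sum_{\text{batches}}\nu_i(p)\,Q_{i'}(p).
\]
For each $p$, the inner sums for all $i,i'$ form one matrix product. The outer sum is the application of a Kronecker power.

\emph{Cost.} An operation in $\mathcal R$ costs $O(q^2)$. Steps 1 and 2 use $O(q)$ products per batch, each of dimensions at most $m_0\times b^q\times|\Gamma|$ up to transposition. Step 3 uses $|\Gamma|$ products of dimensions $m_0\times\lceil M/b^q\rceil\times m_0$. Since $b^q=2^{\gamma q}$ and $|\Gamma|=2^{\gamma'q}$, the total costs are
\[
2^{q(R-\gamma+\omega(\kappa/2,\gamma,\gamma')+o(1))}
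\qquad\text{and}\qquad
2^{q(\gamma'+\omega(\kappa/2,R-\gamma,\kappa/2)+o(1))},
\]
respectively. All other work is at most $\poly(q)$ times the total size of the matrices in these products. By~\eqref{eq:exponents}, the whole computation takes $M^{\tau+o(1)}$ operations.
\end{proof}

\section{Recovery Schemes and Their Composition.}\label{sec:schemes}

Every query we construct has size $\poly(N)$, and every sparsity parameter is $O(N)$. Let $P$ be one fixed, sufficiently large power of $2\log N$. It pays for elementary tasks such as evaluating a character, applying a homomorphism or accessing a dictionary. It does not change during our recursions.

\begin{definition}[Scheme]
A \emph{$k$-scheme of cost $\beta\ge1$} for $G$ consists of at most $\beta$ queries, each of size at most $\beta k^{1+\e}$, and a deterministic decoder. For every twist $w$ and every $k$-sparse $c\in\C^G$, the decoder computes $c$ from the answers of $c$ and the values of $w$ on the characters in the queries. Listing the queries and decoding take time at most $P\beta^3k^\theta$.
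\end{definition}

We sometimes run a decoder on a vector that is not $k$-sparse. If it exceeds its time bound, attempts an undefined operation, or finds more than $k$ entries, we let it return zero. Thus its output is always $k$-sparse.

Subtraction fits within the decoding time. By Lemma~\ref{lem:sum} and $\tau+\e\le2$, the answers of a known $O(\beta k)$-sparse vector to $O(\beta)$ queries of size $O(\beta k^{1+\e})$ can be computed in time
\begin{equation}\label{eq:subtract}
O\big(P\beta\,(\beta k^{1+\e})^{\tau+\e}\big)=O(P\beta^3k^\theta).
\end{equation}

\subsection{Two basic schemes.}

\begin{lemma}[Cyclic groups]\label{lem:prony}
For every $k$, the group $\Z_m$ has a $k$-scheme of cost $O(1)$.
\end{lemma}

\begin{proof}
Let $\chi=\chi_1$, and take the least $q$ with $2^{Rq}\ge2k$. We use one query. For $j\in[q]$ and $1\le i\le R$, the $i$-th character of unit $j$ is $\chi$ to the power $2^{Rj+\min\{i-1,\kappa\}}$. In unit $j$, the variable $y$ is then a known non-zero multiple of $\chi^{2^{Rj+\kappa}}$. So the answer consists of known non-zero multiples of the sums $\sum_fc(f)\chi(f)^e$ for $e\in[2^{Rq}]$.

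The rest is Prony's method. The fast Euclidean algorithm~\cite{GG13} gives the minimal polynomial $F_0(X)=\prod_{f\in\supp c}(X-\chi(f))$ of this sequence. We find its roots by Graeffe's iteration, as in~\cite{GHL16}. Define $F_{j+1}(X^2)=F_j(X)F_j(-X)$. The only possible root of $F_{\log m}$ is $1$. The roots of $F_j$ are among the at most $2k$ square roots of the roots of $F_{j+1}$. We represent these candidates by their exponents and test them by multipoint evaluation. This yields $\supp c$. Finally, a transposed Vandermonde system gives the coefficients~\cite{KL88}. All steps take time $\wt O(k)$.
\end{proof}

\begin{lemma}[Full transform on the cube]\label{lem:walsh}
For every $k$, the group $\Z_2^r$ has a $k$-scheme of cost $O(1+2^r/k^{1+\e})$.
\end{lemma}

\begin{proof}
Append fewer than $R$ zero coordinates so that $R$ divides the dimension, and let the single query be the list of coordinate characters. Let $w_i$ be their twists. The map from $c$ to its answer is a Kronecker product of Vandermonde matrices. Each factor has either the two nodes $\pm w_i$, or the $a$ nodes $\sum_{l=1}^B\pm2^lw_{i+l}$ for some $i$. In both cases the nodes are distinct, because $|w_i|=1$ and $2^l>\sum_{1\le l'<l}2^{l'}$. So we can invert the map in time $O(r2^r)$.
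\end{proof}

\subsection{Composition.}

In the next lemma, $\pi$ either drops a coordinate or reduces all coordinates modulo a divisor of $m$. In both cases, coset representatives and extensions of characters from the kernel are explicit.

\begin{lemma}[Composition]\label{lem:compose}
Let $\pi:G\to G_1$ be surjective with kernel $G_2$, and let $1\le k_1\le k$. Suppose that $G_1$ has $s$-schemes of cost $\beta_1$ for all $s\le k_1$, and that $G_2$ has $s$-schemes of cost $\beta_2$ for all $s\le 8k$. Then $G$ has a $k$-scheme of cost $O(\beta_1\beta_2\log 2k)$, under the promise that $\supp c$ meets at most $k_1$ cosets of $G_2$.
\end{lemma}

For $k_1=k$ the promise always holds.

\begin{proof}
Fix an extension $\wt\psi$ to $G$ of every character $\psi$ of $G_2$. For $i=0,\dots,\lceil\log_4k\rceil$ put
\[
s_i=2\cdot4^i,\qquad K_i=\min\{k_1,\lfloor 4k/4^i\rfloor\},
\]
so that $K_i\ge1$ and $K_is_i\le8k$. Stage $i$ uses all concatenations of a query of the $K_i$-scheme for $G_1$, composed with $\pi$, and a query of the $s_i$-scheme for $G_2$, extended to $G$. These are at most $\beta_1\beta_2$ queries of size at most $\beta_1\beta_2(8k)^{1+\e}$.

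\emph{One stage.} Suppose that we have the stage-$i$ answers of a vector $c'$ whose support meets at most $K_i$ cosets. Each entry of the answer to an extended query has the form $\sum_fc'(f)g(f)$ for a function $g$ on $G$. Fix such a $g$. Concatenation of queries corresponds to the tensor product. So the stage-$i$ answers contain the answers of $\pi_*(gc')$ to the scheme for $G_1$, under the twist $\psi\mapsto w(\psi\circ\pi)$. This vector is $K_i$-sparse, and we decode it.

Having done so for all $g$, we know $\sum_{f\in f_0+G_2}c'(f)g(f)$ for every $g$ and every coset $f_0+G_2$. For a fixed coset, these numbers are the answers of $c'(f_0+\cdot)\in\C^{G_2}$ to the $s_i$-scheme, under the twist $\psi\mapsto w(\wt\psi)\wt\psi(f_0)$. We run the decoder on each of the at most $K_i$ cosets with a non-zero answer, and output zero on the others. The output has at most $s_i$ entries in each coset. It equals $c'$ on every coset in which $c'$ has at most $s_i$ entries. (An $s_i$-sparse vector whose answers vanish is zero.)

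\emph{The decoder.} Start with $\wt c=0$. In stage $i$, subtract the answers of $\wt c$ from those of $c$, apply the procedure above to $c'=c-\wt c$, and add the output to $\wt c$.

We claim that before stage $i$, we have $\wt c=c$ on every coset with at most $4^{i-1}$ elements of $\supp c$, and that the same holds with $4^i$ after the stage. The claim is trivial before stage $0$. If it holds before stage $i$, then $\supp c'$ meets at most $K_i$ cosets, so the procedure applies. Moreover, $\wt c$ has at most $\sum_{j<i}s_j<4^i$ entries in each coset. Hence $c'$ has at most $s_i$ entries in every coset with at most $4^i$ elements of $\supp c$, and the stage makes all those cosets correct. After the last stage, $\wt c=c$.

\emph{Cost.} Stage $i$ calls the decoder for $G_1$ at most $\beta_2^2s_i^{1+\e}$ times and the decoder for $G_2$ at most $K_i$ times. Since $\theta\ge1+\e$, this takes time
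\[
\beta_2^2s_i^{1+\e}\cdot P\beta_1^3K_i^\theta+K_i\cdot P\beta_2^3s_i^\theta=O\big(P(\beta_1\beta_2)^3k^\theta\big).
\]
The vector $\wt c$ always has $O(k\log2k)$ entries, and each query needs one subtraction. So~\eqref{eq:subtract}, with $\beta=\beta_1\beta_2\log2k$, covers all subtractions.
\end{proof}

Induction on $r$, with $G_1=\Z_m^{r-1}$ and $G_2=\Z_m$, gives the following.

\begin{corollary}[Low dimension]\label{cor:lowdim}
For every $k$, the group $\Z_m^r$ has a $k$-scheme of cost $(2\log2k)^{O(r)}$.
\end{corollary}

\section{Hashing and Dimension Reduction.}\label{sec:hash}

\subsection{Voting.}

\begin{definition}[Hash families and isolation]
A \emph{hash family} consists of explicit homomorphisms $A_{\sigma,i,j}=A_{\sigma,j,i}:G\to G'$, indexed by \emph{seeds} $\sigma\in\Sigma$ and by $i,j\in I$. A seed $\sigma$ \emph{isolates} $f\in G$ from $S\subseteq G$ if there is an $i\in I$ such that
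\[
A_{\sigma,i,j}f\ne A_{\sigma,i,j}f'\qquad\text{for all }j\in I\text{ and all }f'\in S\setminus\{f\}.
\]
We call $f$ \emph{safe} for $S$ if more than half of the seeds isolate it from $S$. Here $f$ need not belong to $S$.
\end{definition}

For $|I|=1$ this is the usual notion, and we write $A_\sigma$. Section~\ref{sec:logdim} needs a larger $I$, because different frequencies will be isolated by different maps.

\begin{lemma}[Voting]\label{lem:vote}
Consider a hash family from $G=\Z_m^r$ to a group $G'$ that has a $k$-scheme of cost $\beta'$. Put $\beta=r|\Sigma||I|^2\beta'$. There are at most $\beta$ queries on $G$, of size $O(\beta k^{1+\e})$, with the following property. From the answers of any $k$-sparse $c$, under any twist, one can compute in time $O(P\beta^3k^\theta)$ a vector $\wt c$ such that $\wt c(f)=c(f)$ for every $f$ that is safe for $\supp c$.
\end{lemma}

\begin{proof}
For every map $A$ in the family and every coordinate character $\chi$ of $G$, compose each query for $G'$ with $A$ and append a unit consisting of $R$ copies of $\chi$. The vector $\Phi(z)$ has the entries $1$ and $z_1$. So we obtain the answers of $A_*c$ and of $A_*(\chi c)$ under the twist $\psi\mapsto w(\psi\circ A)$, and we decode both vectors.

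For every $A$ and every $f'\in\supp A_*c$, form the $r$ ratios $A_*(\chi c)(f')/A_*c(f')$. If all are $m$-th roots of unity, find their exponents bit by bit, and declare the resulting frequency a \emph{candidate}. There are at most $k|\Sigma||I|^2$ candidates. They include every element of $\supp c$ that some seed isolates from $\supp c$.

For a candidate $f$, say that $\sigma$ \emph{votes} for $v\in\C$ if there is an $i$ such that $(A_{\sigma,i,j})_*c\,(A_{\sigma,i,j}f)=v$ for all $j$. By the symmetry in $i$ and $j$, a seed votes for at most one value. A seed that isolates $f$ votes for $c(f)$. Let $\wt c(f)$ be the value with more than $|\Sigma|/2$ votes. If there is no such value, or if $f$ is not a candidate, let $\wt c(f)=0$. This is correct at every safe $f$.

We made $O(r|\Sigma||I|^2)$ calls to the decoder, and the votes take time $O(Pk|\Sigma|^2|I|^4)$.
\end{proof}

\subsection{Expanders over $\Z_m$.}

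Call a family $(A_\sigma)$ \emph{$(K,\eta)$-expanding} if $\E_\sigma|A_\sigma(U)|\ge(1-\eta)|U|$ whenever $|U|\le K$.

\begin{lemma}\label{lem:expander}
Let $k\le m^r$ and $\ell=2r\log m$. In time $\ell^{O(1)}$ one can construct a $(2k,1/20)$-expanding family of $\ell^{O(1)}$ homomorphisms $\Z_m^r\to\Z_m^{r'}$, where $2k\le2^{r'}\le k^{1+\e}\ell^{O(1)}$.
\end{lemma}

\begin{proof}
Put $K=2k$ and $\eta=1/(20\log m)$. Let $g$ be the least power of two that is at least $r\lceil\log K\rceil/\eta$. Apply Theorem~\ref{thm:guv} with $h=g^{\lceil1/\e\rceil}$, $Q=gh$ and $t=\lceil\log_hK\rceil$, and restrict it to polynomials with coefficients in $\F_2$. We get a $(K,\eta)$-expanding family of $Q=\ell^{O(1)}$ linear maps $\F_2^r\to\F_2^{r'}$, where $K\le 2^{r'}=Q^t\le(hK)^{1+\e}$. We now read their $0/1$ matrices over $\Z_m$.

Let $U\subseteq\Z_m^r$ with $|U|\le K$. Fix $j\in[\log m]$ and a residue class $C$ of $U$ modulo $2^j$. List its subclasses modulo $2^{j+1}$ as $C_1,C_2,\dots$, in order of non-increasing size. They are labelled by distinct vectors $v_1,v_2,\ldots\in\F_2^r$ of $j$-th binary digits. Call $C_i$ \emph{lost} if $A_\sigma v_i=A_\sigma v_{i'}$ over $\F_2$ for some $i'<i$.

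For every $i$, the expected number of lost subclasses among $C_1,\dots,C_i$ is at most $\eta i$. Since the sizes are non-increasing, summation by parts bounds the expected total size of the lost subclasses by $\eta|C|$. Summing over $C$ and $j$, the expected number of elements of $U$ that lie in some lost subclass is at most $|U|/20$.

The map $A_\sigma$ is injective on the remaining elements. Indeed, if $j$ is the lowest digit at which two of them differ, then their images differ modulo $2^{j+1}$.
\end{proof}

\begin{lemma}[Dimension reduction]\label{lem:reduce}
In the notation of Lemma~\ref{lem:expander}, if $\Z_m^{r'}$ has a $k$-scheme of cost $\beta'$, then $\Z_m^r$ has a $k$-scheme of cost $\ell^{O(1)}\beta'$.
\end{lemma}

\begin{proof}
Use the family of Lemma~\ref{lem:expander}, and let $|S|=s$ with $1\le s\le k$. We claim that at most $s/2$ frequencies are unsafe for $S$. Otherwise take a set $Z$ of $\lfloor s/2\rfloor+1\le s$ unsafe frequencies, and let $U=S\cup Z$. The number of elements of $U$ that share their image with another element of $U$ is at most $2(|U|-|A_\sigma(U)|)$. Its expectation is therefore at most $s/5$. By the choice of $Z$, it is also at least $|Z|/2>s/4$, a contradiction.

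So subtracting the output of Lemma~\ref{lem:vote} at least halves the sparsity. We update the answers by~\eqref{eq:subtract} and repeat with the same queries. After at most $\log2k\le\ell$ rounds the residual is zero.
\end{proof}

\begin{corollary}[Small exponent]\label{cor:smallexp}
For every $k$, the group $\Z_{2^\lambda}^r$ has a $k$-scheme of cost $(2r\log2k)^{O(\lambda)}$.
\end{corollary}

\begin{proof}
For $\lambda=1$ we may assume $k\le2^r$, and Lemmas~\ref{lem:reduce} and~\ref{lem:walsh} give cost $(2r)^{O(1)}$. Now use induction and Lemma~\ref{lem:compose}, with $G_1=\Z_{2^{\lambda-1}}^r$ and $G_2\cong\Z_2^r$.
\end{proof}

\section{Recovery in Logarithmic Dimension.}\label{sec:logdim}

Corollaries~\ref{cor:lowdim} and~\ref{cor:smallexp} are both too expensive when $r\approx\log k$ and $m$ is large. This section treats that case.

\begin{theorem}\label{thm:logdim}
Let $r\ge2$ and $k\le2^{r-1}$. For every $m$, the group $\Z_m^r$ has a $k$-scheme of cost $2^{O(r^{5/6}\log^2r)}$.
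\end{theorem}

\subsection{The hash family.}

Put
\[
h=\lceil r^{1/2}\rceil,\qquad D=\lceil r^{1/3}\rceil,\qquad J=\lceil r^{1/6}\rceil,\qquad
\Delta=2^{h+1},\qquad u=\lceil\log(4r\Delta)\rceil.
\]
Cut each $f\in\Z_m^r$ into $\lceil r/D\rceil$ \emph{blocks} $f_\nu\in\Z_m^D$, padding the last one with zeros. For a set $H$ of block indices, let $f_H=(f_\nu)_{\nu\in H}$. Let $I$ be the family of all such sets with $|H|\le h$, so that $|I|\le(r+1)^h$. Let $L=2^\lambda$ be the least power of two with
\begin{equation}\label{eq:L}
L^J\ge16\,\Delta\,r\,2^h\,|I|.
\end{equation}
Then $\lambda=O(r^{1/3}\log r)$.

Assume in this subsection that $m>L$. A \emph{class} is a coset of the subgroup $\{f:Lf=0\}\cong\Z_L^r$.

A seed is a pair $\sigma=(T,\alpha)$ with $T\in[L]^{J\times D}$ and $\alpha\in\F_{2^u}$. Let $V_\alpha$ be the $0/1$ matrix whose columns are the binary representations of $1,\alpha,\dots,\alpha^{r-1}$. Both matrices act over $\Z_m$. For a uniformly random seed,
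\begin{align}
\Pr[T\delta=0]&\le L^{-J}&&\text{if }\delta\in\Z_m^D\text{ and }L\delta\ne0,\label{eq:far}\\
\Pr[V_\alpha\delta=0]&\le\frac{r}{2^u}\le\frac1{4\Delta}&&\text{if }\delta\in\Z_m^r\text{ and }\delta\ne0.\label{eq:near}
\end{align}
For~\eqref{eq:far}, some coordinate of $\delta$ has order greater than $L$. In each row of $T$, the $L$ choices of the corresponding entry therefore give distinct results. For~\eqref{eq:near}, write $\delta=2^j\delta'$ with $2^j<m$ and $\delta'\not\equiv0\pmod2$. If $V_\alpha\delta=0$, then $\alpha$ is a root of the non-zero polynomial with coefficients $\delta'\bmod2$.

Define
\[
A_{\sigma,H}f=\big(V_\alpha f,\ (Tf_\nu)_{\text{all }\nu},\ f_H\big).
\]
Our hash family is $A_{\sigma,H,H'}=A_{\sigma,H\cup H'}$ for $H,H'\in I$. After padding with zeros, these maps take values in $\Z_m^{r''}$, and
\begin{equation}\label{eq:sizes}
r''=u+J\lceil r/D\rceil+2hD=O(r^{5/6}),\qquad |\Sigma||I|^2=L^{JD}2^u|I|^2=2^{O(r^{5/6}\log r)}.
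\end{equation}

\begin{lemma}[Isolation in small classes]\label{lem:isolate}
Let $S\subseteq\Z_m^r$ with $|S|\le k\le2^{r-1}$. Among the classes with at most $\Delta$ elements of $S$, at most $k/\Delta$ contain a frequency that is unsafe for $S$.
\end{lemma}

\begin{proof}
Suppose not. Choose a set $Z$ of $\lfloor k/\Delta\rfloor+1\le k$ unsafe frequencies from distinct such classes. Let $U=S\cup Z$, so that $|U|\le2k\le2^r$.

For $f\in U$ and a set $H$ of block indices, define the \emph{cell} $U(f,H)=\{g\in U:g_H=f_H\}$. A value $v\in\Z_m^D$ is \emph{popular} at block $\nu$ of a cell if at least a $2^{-h}$ fraction of the elements $g$ of the cell have $g_\nu=v$. Each block of a cell has at most $2^h$ popular values.

For $f\in U$, start with $H=\emptyset$. While some $f_\nu$ is unpopular at block $\nu$ of $U(f,H)$, add $\nu$ to $H$. Each step shrinks the cell by a factor greater than $2^h$, and the cell always contains $f$. So the process stops after at most $r/h\le h$ steps, at a set $H(f)\in I$. Every block of $f$ is popular in $U(f,H(f))$. None of this depends on the seed.

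Call a pair $(g,H)\in U\times I$ \emph{bad} if, for some $\nu$ and some value $v$ popular at block $\nu$ of $U(g,H)$, we have $L(v-g_\nu)\ne0$ and $Tv=Tg_\nu$. By~\eqref{eq:far} and~\eqref{eq:L}, the expected number of bad pairs is at most
\[
2k\,|I|\cdot r\,2^hL^{-J}\le\frac{k}{8\Delta}.
\]
We use bad pairs through the following observation.
\begin{itemize}
\item[$(*)$] If $f,g\in U$ lie in different classes and $A_{\sigma,H(f)}f=A_{\sigma,H(f)}g$, then $(g,H(f))$ is bad.
\end{itemize}
Indeed, $U(g,H(f))=U(f,H(f))$, and some block has $L(f_\nu-g_\nu)\ne0$. The value $v=f_\nu$ is popular at this block, and $Tv=Tg_\nu$.

Call $f\in Z$ \emph{crowded} if $V_\alpha f=V_\alpha g$ for some $g\in S\setminus\{f\}$ in the class of $f$. By~\eqref{eq:near}, this has probability at most $1/4$.

Now fix a seed. Consider an $f\in Z$ that is not isolated from $S$, is not crowded, and for which $(f,H(f))$ is not bad. Since $f$ is not isolated, some $g\in S\setminus\{f\}$ collides with it under $A_{\sigma,H(f)}$. Since $f$ is not crowded, $g$ lies in another class. By $(*)$ the pair $(g,H(f))$ is bad, and we charge $f$ to it.

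No pair is charged twice. If distinct $f,f'\in Z$ were charged to the same pair, then $H(f)=H(f')$, and $f$ and $f'$ would collide under $A_{\sigma,H(f)}$. They lie in different classes, so $(*)$ would make $(f',H(f'))$ bad, which we excluded.

Hence the number of non-isolated elements of $Z$ is at most the number of crowded elements plus twice the number of bad pairs. Its expectation is at most $|Z|/4+k/(4\Delta)<|Z|/2$. But every element of $Z$ fails to be isolated with probability at least $1/2$, a contradiction.
\end{proof}

\subsection{The recursion.}

\begin{proof}[Proof of Theorem~\ref{thm:logdim}]
Fix $r$. We construct, by induction on $t$, a cost bound $\beta_t$ valid for all $m$ and all $k\le2^{r-1}$ with $k<2^{ht}$. For $t=0$ there is nothing to prove, and we put $\beta_0=1$. If $m\le L$, Corollary~\ref{cor:smallexp} gives cost $r^{O(\lambda)}$. So assume $m>L$, and let $c$ be $k$-sparse.

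\emph{First phase.} Apply Lemma~\ref{lem:vote} to the hash family above, using Corollary~\ref{cor:lowdim} for $\Z_m^{r''}$. By~\eqref{eq:sizes} this has cost $2^{O(r^{5/6}\log r)}$. Then set the output $\wt c$ to zero on every class in which it has more than $\Delta$ entries.

At most $k/\Delta$ classes have more than $\Delta$ elements of $\supp c$. By Lemma~\ref{lem:isolate}, at most $k/\Delta$ further classes contain an unsafe frequency. On all other classes $\wt c=c$. It follows that $\wt c$ and $c-\wt c$ are both $3k$-sparse, and that $\supp(c-\wt c)$ meets at most $2k/\Delta=k/2^h$ classes. If $k<2^h$, we are done.

\emph{Second phase.} Otherwise, apply Lemma~\ref{lem:compose} with sparsity $3k$ and $k_1=\lfloor k/2^h\rfloor$ to reduction modulo $m/L$. The cosets of its kernel are the classes. The quotient $\Z_{m/L}^r$ has the required schemes of cost $\beta_{t-1}$, because $k_1<2^{h(t-1)}$. The kernel $\Z_L^r$ has the required schemes of cost $r^{O(\lambda)}$, by Corollary~\ref{cor:smallexp}. The queries of the resulting scheme do not depend on $c$. We subtract the answers of $\wt c$ using~\eqref{eq:subtract} and decode $c-\wt c$.

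In all cases we may therefore take
\[
\beta_t=2^{O(r^{5/6}\log r)}+r^{O(\lambda)}\beta_{t-1}.
\]
Since $k<2^r\le2^{h^2}$, the value $t=h$ suffices. Finally, $h\lambda\log r=O(r^{5/6}\log^2r)$, which gives the stated cost.
\end{proof}

\section{Proofs of the Main Theorems.}\label{sec:final}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
Apply Lemma~\ref{lem:reduce} to $\Z_n^d$. It reduces the problem to $\Z_n^r$, where $2k\le2^r=\wt O(k^{1+\e})$, and we may assume $r\ge2$. Theorem~\ref{thm:logdim} gives a $k$-scheme for $\Z_n^r$ of cost $2^{o(r)}=O(2^{\e r/2})$. So $\Z_n^d$ has a $k$-scheme of cost $\beta=\wt O(k^\e)$.

The queries of this scheme depend only on $n,d,k$. By Lemma~\ref{lem:samples}, the answers of $\wh x$ are obtained from non-adaptive samples, and both the number of samples and the time are
\[
\wt O\big(\beta(\beta k^{1+\e})^\rho\big)=\wt O\big(k^{\rho+(1+2\rho)\e}\big).
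\]
Listing the queries and decoding take time $P\beta^3k^\theta=\wt O(k^{\tau+6\e})$. Rescaling $\e$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:fast}]
Take $(\kappa,B,b)=(13,4,32)$. Then $R=17$, $a=16$, $\gamma=5$ and $\gamma'=\log47<5.555$. We have
\[
17\rho=13+\log\binom{19}{4}=13+\log3876<24.921.
\]
Theorem~\ref{thm:mm} gives
\[
\omega(6.5,12,6.5)\le\frac{198.25^2}{2028}<19.381,\qquad
\omega(6.5,5,5.555)\le\frac{96.3825^2}{722.15}<12.864.
\]
So $17\tau<\max\{5.555+19.381,\ 12+12.864\}=24.936$. Since $17\cdot1.467=24.939$, Theorem~\ref{thm:general} with a small enough $\e$ gives the claim.
\end{proof}

With the schoolbook bound $\omega(u,v,w)\le u+v+w$, the same parameters give $17\tau<30.555$, and hence an exponent below $1.8$.

\begin{proof}[Proof of Theorem~\ref{thm:few}]
Take $(\kappa,B,b)=(5,1,4)$. Then $R=6$, $a=2$, $\rho=1$, $\gamma=2$ and $\gamma'=\log5<2.322$. Theorem~\ref{thm:mm} gives
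\[
\omega(2.5,4,2.5)\le\frac{26.25^2}{100}<6.891,\qquad
\omega(2.5,2,2.322)\le\frac{15.449^2}{46.44}<5.140.
\]
So $6\tau<\max\{2.322+6.891,\ 4+5.140\}=9.213<6\cdot1.536$. Theorem~\ref{thm:general} with a small enough $\e$ gives the claim.
\end{proof}

\end{document}
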